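\documentclass[leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\LL}{\mathbb L}
\newcommand{\E}{\mathcal E}
\newcommand{\ep}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dv}{div}

\title{Convergence of nonmonotone approximations\\ of multidimensional scalar conservation laws}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study approximations of scalar conservation laws which do not preserve order, in any dimension and with no convexity or nondegeneracy condition on the flux. We prove that every consistent conservative difference scheme whose linearization at a constant state is dissipative of order two is bounded and converges to the Kru\v zkov solution, for all measurable data uniformly close to that state. We also prove that diffusive-dispersive approximations converge to the Kru\v zkov solution at the critical scaling $\delta=K\ep^2$, for data of any size, when $|K|$ is below a threshold which depends on the flux and the size of the data. Both results follow from a Harnack inequality for signed kernels.
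\end{abstract}

\section{Introduction}
Monotone approximations of the conservation law
\begin{equation}\label{cl}
u_t+\dv f(u)=0\,,\qquad u(0,\cdot)=u_0\in L^\infty(\R^d)\,,
\end{equation}
have been well understood for decades (see Kru\v zkov~\cite{Kr} for vanishing viscosity, and Harten, Hyman and Lax~\cite{HHL}, Kuznetsov~\cite{Ku} and Crandall and Majda~\cite{CM} for difference schemes). Comparison with constants gives a uniform bound, and it also gives all the entropy inequalities which single out the solution. A basic question is whether these conclusions survive when the approximation is dissipative but has no maximum principle.

For difference schemes, Strang~\cite{St} showed that linear stability implies convergence as long as the solution is smooth. After shocks form this can fail~\cite{HHL}, and the convergence theorems rely on nonlinear structure built into the scheme. Majda and Osher~\cite{MO} added a nonlinear viscosity to obtain one entropy inequality, and Coquel and LeFloch~\cite{CL} limited the antidiffusive flux by a power of the mesh size. More recent results for entropy stable methods assume a uniform bound on the approximations. Under this assumption, Chatterjee and Fjordholm~\cite{CF} obtained weak solutions satisfying one entropy inequality in several dimensions, and Wei and Shu~\cite{WS} obtained the entropy solution for strictly convex fluxes in one dimension.

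The same difficulty arises for equations with viscosity $\ep$ and dispersion $\delta$, first studied by Schonbek~\cite{Sc}. Kondo and LeFloch~\cite{KL} proved convergence to the Kru\v zkov solution in every dimension when $\delta=o(\ep^2)$. At the critical scaling $\delta=K\ep^2$, subsequences converge to weak solutions in one dimension~\cite{Sc,KL}, and also in several dimensions for nondegenerate fluxes (Hwang and Tzavaras~\cite{HT}). For a strictly convex flux in one dimension, a single entropy identifies a bounded limit (Panov~\cite{Pa}; De Lellis, Otto and Westdickenberg~\cite{DOW}). In general the limit may contain nonclassical shocks (Jacobs, McKinney and Shearer~\cite{JMS}; LeFloch~\cite{Le}), and Kondo and LeFloch conjectured, in one dimension, that the whole family nevertheless converges. In several dimensions, Chen, Ravichandar and Shen~\cite{CRS} have recently treated large perturbations of one planar shock. To our knowledge, the multidimensional limit has not been identified for general data and any fixed $K\ne0$.

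In this paper we answer the question in both settings when the nonlinearity is weak compared with the dissipation. For difference schemes we assume only a condition on the amplification factor at one constant state, and we obtain boundedness and convergence for all data close to that state in $L^\infty$. For diffusion-dispersion we obtain convergence of the whole family to the Kru\v zkov solution for small $|K|$, or for any $K$ and data of small oscillation. The smallness does not depend on the mesh size, on $\ep$ or on the time interval. It cannot be removed from the second result, and we prove nothing about the regime of nonclassical shocks.

After a change of scale, both approximations advance by convolution with a signed kernel close to a Gaussian, plus a term which is quadratic in the distance to any given constant. The negative part of the kernel is harmless on nonnegative functions whose values at nearby points are comparable. This principle is familiar from the exponential ordering of Smith and Thieme~\cite{ST} for delay equations. Here the comparability has to be proved, uniformly in time, for the positive and negative parts of $u-k$. We do so with exponential weights in the spirit of Davies~\cite{Da}, built from the Cram\'er transform of the kernel.

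Section~\ref{prelim} fixes the notation and introduces the class of admissible sequences. The Harnack inequality is proved in Section~\ref{harnack}. In Section~\ref{conv} we deduce that admissible sequences are bounded and converge to entropy solutions. Sections~\ref{schemes} and~\ref{disp} contain the two applications, Theorems~\ref{scheme} and~\ref{dispersion}.

\section{Some preliminaries}\label{prelim}
Let $f\in C^2(\R,\R^d)$. A Young measure $\nu_{t,x}$ on $(0,\infty)\times\R^d$, supported in a fixed compact interval, is an \emph{entropy measure-valued solution} of~\eqref{cl} if
\begin{multline}\label{mv}
\iint\!\!\int\big(|u-k|\,\varphi_t+\operatorname{sgn}(u-k)(f(u)-f(k))\cdot\nabla\varphi\big)\,d\nu_{t,x}(u)\,dx\,dt\\
+\int|u_0-k|\,\varphi(0,x)\,dx\ge0
\end{multline}
for all $k\in\R$ and all nonnegative $\varphi\in C_c^\infty([0,\infty)\times\R^d)$. We will use the following result of Kru\v zkov~\cite{Kr} and DiPerna~\cite{Di} (see~\cite{Ch} for this form of the initial condition).

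\begin{theorem}\label{unique}
Problem~\eqref{cl} has exactly one entropy measure-valued solution. It has the form $\delta_{u(t,x)}$ with $u\in L^\infty\cap C([0,\infty),L^1_{\rm loc})$. The function $u$ is called the Kru\v zkov solution.
\end{theorem}

Let $\eta>0$ be small. We treat simultaneously two choices of the underlying space $\LL$.
\begin{itemize}
\item[] Case I: $\LL=\R^d$, with Lebesgue measure and the usual divergence.
\item[] Case II: $\LL$ is the lattice generated by a basis $l_1,\dots,l_d$ of $\R^d$ with $\sum|l_i|\le\eta$. Each point has mass $|\det(l_1,\dots,l_d)|$. For a vector field $J=\sum J^il_i$ we put $|J|=\sum|J^i||l_i|$ and $\dv J(x)=\sum(J^i(x+l_i)-J^i(x))$.
\end{itemize}
Integrals, convolutions and the pairing $\ip{\cdot}{\cdot}$ refer to this measure. In Case II, functions on $\LL$ are extended to $\R^d$ as constants on the cells when needed. We write
\begin{gather*}
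\Gamma(y)=(4\pi)^{-d/2}e^{-|y|^2/4}\,,\qquad \rho(y)=e^{-5|y|}\,,\\
O[v](x)=\Big(\int\rho(y)\,|v(x-y)-v(x)|^2\,dy\Big)^{1/2}.
\end{gather*}
Unless otherwise stated, $c$ and $C$ are positive constants which depend only on $d$.

\begin{definition}\label{adm}
Let $g\in C^2(\R,\R^d)$ and $M_0>0$. A finite or infinite sequence $v_0,v_1,\dots$ of bounded continuous functions on $\LL$ is \emph{$\eta$-admissible} for $(g,M_0)$ if the following holds. For each $k\in[-2,2]$ there is a kernel $G_k$ such that, whenever $v_{n+1}$ is defined, $|v_n|\le2$ and
\begin{equation}\label{step}
v_{n+1}-k=G_k*(v_n-k)+\dv J_{n,k}\,,
\end{equation}
where $J_{n,k}$ is a vector field (of class $C^1$ in Case I) and
\begin{itemize}
\item[(A1)] $\int G_k=1$, $\int y\,G_k(y)\,dy=g'(k)$ and $|G_k-\Gamma|\le\eta\rho$;
\item[(A2)] $|J_{n,k}|+|\dv J_{n,k}|\le\eta\,\rho*(v_n-k)^2$;
\item[(A3)] $|J_{n,k}+g(v_n)-g(k)-g'(k)(v_n-k)|\le M_0\,O[v_n]$.
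\end{itemize}
\end{definition}

The kernels may change sign. Increasing $\eta$ only weakens these conditions.

\section{A Harnack inequality for signed kernels}\label{harnack}
Throughout this section $G$ is a kernel with $|G-\Gamma|\le\eta\rho$, and
\[
G^\dagger\phi(y)=\int G(z)\,\phi(y+z)\,dz
\]
is the adjoint of convolution with $G$. We will construct a supersolution of the adjoint iteration which is negative on paths of small speed, positive on paths of large speed, and exponentially small in time. It has almost no margin at intermediate speeds. There the nonlinear term will be controlled by a weighted $L^2$ estimate.

The function $\lambda(p)=\log\int G(z)e^{-p\cdot z}dz$ equals $|p|^2+O(\eta)$ in $C^2(\{|p|\le4\})$. In Case II this also uses that the Riemann sums of the Gaussian integrals have error $O(\eta)$. Hence, for small $\eta$ and $|\xi|\le7$, the equation $\nabla\lambda(p)=\xi$ has a unique solution $p(\xi)$ with $|p|<4$. The function $I(\xi)=p(\xi)\cdot\xi-\lambda(p(\xi))$ satisfies $\nabla I=p$ and $I=|\xi|^2/4+O(\eta)$ in $C^2$.

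Fix a smooth function $\tau$ on $\R$ with $\tau=0$ on $(-\infty,3]$, $0<\tau'<1/2$ on $(3,\infty)$, and $\tau(r)=\frac12((r-4)^2+1)^{1/2}$ for $r\ge5$. This is possible because the prescribed value $\tau(5)$ is less than $1$. Fix a smooth function $W$ on $[0,\infty)$ which is constant near $0$, satisfies $W>0$ and $|W'|\le1$ on $[0,2)$, and equals $-\tau^2$ on $[2,\infty)$. Let $\zeta$ be a smooth cutoff equal to $1$ for $|\xi|\le6$ and to $0$ for $|\xi|\ge7$. We define
\begin{gather*}
S(\xi)=|\xi|^2/4+W(|\xi|)+\zeta(\xi)\big(I(\xi)-|\xi|^2/4\big)\,,\\
H=S-\xi\cdot\nabla S+\lambda(\nabla S)\,,\qquad H_2=S-\xi\cdot\nabla S+\tfrac12|\nabla S|^2\,.
\end{gather*}
For small $\eta$ we have $S\ge c(1+|\xi|)$ and $|\nabla S|\le3$, and $S=2|\xi|-17/4$ for $|\xi|\ge7$. In particular $H$ and $H_2$ are bounded.

\begin{lemma}\label{signs}
There are $c_0>0$ and a set $\mathcal A\subset\R^d$ such that, for small $\eta$,
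\begin{itemize}
\item[\rm(i)] $H\ge0$ for $|\xi|\le3$, $H\le0$ for $|\xi|\ge2$, and $\nabla\lambda(\nabla S)=\xi$ for $2\le|\xi|\le3$;
\item[\rm(ii)] $H_2\le-1/4$ on $\mathcal A$, and $|H|\ge c_0$ outside $\mathcal A$.
\end{itemize}
\end{lemma}

\begin{proof}
For $|\xi|\le6$ we have $S=I+W$. Since $\xi=\nabla\lambda(p)$,
\[
H=W+\lambda(p+\nabla W)-\lambda(p)-\nabla\lambda(p)\cdot\nabla W=W+(1+O(\eta))\,W'^2\,.
\]
For $3\le|\xi|\le6$ this equals $-\tau^2(1-4(1+O(\eta))\tau'^2)\le-c\,\tau^2$. For $|\xi|\ge6$ we have $H=-1/4+O(\eta)$. For $2\le|\xi|\le3$ we have $W=W'=0$ and $\nabla S=p$. This proves (i). On this last annulus $H_2=-|\xi|^2/8+O(\eta)\le-1/2+O(\eta)$, so (ii) holds with a slightly larger annulus $\mathcal A$.
\end{proof}

Fix a smooth $b\colon\R^d\to[-1,1]$ with $b=-1$ for $|\xi|\le2$ and $b=1$ for $|\xi|\ge3$. For $j\ge1$ we write $\xi=y/j$ and put
\begin{gather*}
\Phi_j(y)=\exp\big(-jS(\xi)+j^{1/2}b(\xi)-j^{1/4}\big)\,,\qquad
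\Psi_j(y)=\exp\big(-jS(\xi)-j^{1/8}\big)\,,\\
\phi_j=\Phi_j-\Psi_j\,,\qquad \Theta_j=\Phi_j+\Psi_j\,,\qquad \overline G=\Gamma+5\eta\rho\,.
\end{gather*}
There is an $a>0$ such that $\Theta_j(y)\le Ce^{-a(j+|y|)}$. Below, $H$ and $H_2$ are evaluated at $y/j$.

\begin{lemma}\label{weights}
There are $c_1>0$ and $j_1$ such that, for small $\eta$, $j\ge j_1$ and every bounded $Q\ge0$,
\begin{gather}
\phi_j-G^\dagger\phi_{j-1}\ge c_1|H|\,\Theta_j\,,\qquad \rho*\Theta_{j-1}\le C\,\Theta_j\,,\label{linear}\\
\ip{\Theta_{j-1}}{(\overline G*Q)^2}\le\big\langle\big(e^{H_2}+C(\eta+j^{-1/2})\big)\Theta_j,\,Q^2\big\rangle\,.\label{square}
\end{gather}
\end{lemma}

\begin{proof}
Let $E_j(y)=e^{-\Sigma(j,y)}$ be either $\Phi_j(y)$ or $\Psi_j(y)$, and regard $j$ as a large real variable. Then $|\nabla\Sigma|\le4$ and $|\partial_j\Sigma|\le C$. All second derivatives of $\Sigma$ in $(j,y)$ are $O(1/j)$; for $|\xi|\ge7$ this follows from $jS(\xi)=2|y|-17j/4$. Taylor's formula gives
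\begin{equation}\label{ratio}
\frac{E_{j-1}(y+z)}{E_j(y)}=e^{\partial_j\Sigma-\nabla\Sigma\cdot z}+O\big(j^{-1}(1+|z|^2)e^{4|z|}\big)\,.
\end{equation}
This yields the second inequality in~\eqref{linear}, and also
\[
G^\dagger E_{j-1}=\big(e^{\partial_j\Sigma+\lambda(\nabla\Sigma)}+O(1/j)\big)E_j\,.
\]
For $E=\Phi$, the term $j^{-1/2}\xi\cdot\nabla b$ in $\partial_j\Sigma$ cancels the term $-j^{-1/2}\nabla\lambda(\nabla S)\cdot\nabla b$ in the expansion of $\lambda(\nabla\Sigma)$, by Lemma~\ref{signs}(i). Therefore
\begin{gather*}
\phi_j-G^\dagger\phi_{j-1}=(1-e^\alpha)\Phi_j+(e^\beta-1)\Psi_j+O(\Theta_j/j)\,,\\
\alpha=H-\tfrac12\,j^{-1/2}b+\tfrac14\,j^{-3/4}\,,\qquad \beta=H+\tfrac18\,j^{-7/8}\,.
\end{gather*}
We distinguish three regions, with $j$ large.
\begin{itemize}
\item If $|\xi|\ge3$, then $b=1$ and $H\le0$. Hence $\alpha\le-|H|-j^{-7/8}$ and $\Psi_j\le\Phi_j/j$.
\item If $|\xi|<3$ and $b\ge\frac34j^{-1/4}$, then $|\xi|>2$ and $H=0$. Hence $\alpha\le-\frac18j^{-3/4}$ and $\beta=\frac18j^{-7/8}$.
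\item If $b<\frac34j^{-1/4}$, then $|\xi|<3$ and $H\ge0$. Hence $\beta=|H|+\frac18j^{-7/8}$, and $\Phi_j/\Psi_j\le\exp(-\frac14j^{1/4}+j^{1/8})\le1/j$.
\end{itemize}
In each region $\phi_j-G^\dagger\phi_{j-1}\ge\big(c(|H|+j^{-7/8})-C/j\big)\Theta_j$, and~\eqref{linear} follows.

To prove~\eqref{square}, expand the square and use
\[
2Q(y)Q(y')\le\frac{E_j(y)Q(y)^2+E_j(y')Q(y')^2}{(E_j(y)E_j(y'))^{1/2}}\,.
\]
By symmetry, $\ip{E_{j-1}}{(\overline G*Q)^2}$ is at most
\[
\int E_j(y)Q(y)^2\iint\overline G(z)\overline G(z')\,\frac{E_{j-1}(y+z)}{(E_j(y)E_j(y+z-z'))^{1/2}}\,dz\,dz'\,dy\,.
\]
As in~\eqref{ratio}, the fraction equals $\exp(\partial_j\Sigma-\nabla\Sigma\cdot(z+z')/2)$ up to an error $O(j^{-1}(1+|z|^2+|z'|^2)e^{2|z|+2|z'|})$. The inner double integral is thus
\[
e^{\partial_j\Sigma+|\nabla\Sigma|^2/2}+O(\eta+j^{-1})=e^{H_2}+O(\eta+j^{-1/2})\,.
\]
We conclude by adding the estimates for $\Phi$ and $\Psi$.
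\end{proof}

The next result is the basic estimate of the paper. The errors $e_i$ may have either sign.

\begin{theorem}\label{H}
There are $\eta_0,a,C>0$, depending only on $d$, with the following property. Let $\eta\le\eta_0$ and $|G-\Gamma|\le\eta\rho$. Let $Q_i$ and $R_i$, for all integers $i\le n$, be functions on $\LL$ with
\[
0\le Q_i\le4\,,\qquad |R_i|\le\eta\,\rho*Q_i^2\,.
\]
Put $X_i=G*Q_i+R_i$, $e_i=Q_{i+1}-X_i$ for $i<n$, and
\[
\E_n=\sum_{i=1}^\infty e^{-ai}\,\big(e^{-a|\cdot|}*|e_{n-i}|\big)\,.
\]
Then, at every point of $\LL$,
\begin{equation}\label{harn}
\rho*Q_n\le C\,(X_n+\E_n)\qquad\text{and}\qquad X_n\ge-C\eta\,\E_n\,.
\end{equation}
\end{theorem}

\begin{proof}
By translation we may take $n=0$ and work at the origin. Let $\theta\in(0,1)$ and $j_0\ge j_1$ be constants to be chosen. For $j\ge j_0$ set
\[
V_j=\ip{\phi_j}{Q_{j_0-j}}+\theta\,\ip{\Theta_j}{Q_{j_0-j}^2}\,.
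\]
Since $Q_i^2\le4Q_i$, we have $Q_{i+1}\le\overline G*Q_i+|e_i|$. As $0\le Q_{i+1}\le4$, it follows that $Q_{i+1}^2\le(\overline G*Q_i)^2+8|e_i|$. Hence, for $j>j_0$ and $i=j_0-j$, Lemma~\ref{weights} gives
\begin{align*}
V_{j-1}-V_j\le{}&-c_1\ip{|H|\Theta_j}{Q_i}+C\ip{\Theta_{j-1}}{|e_i|}\\
&+\big\langle\big[C\eta+\theta(e^{H_2}-1+Cj^{-1/2})\big]\Theta_j,\,Q_i^2\big\rangle\,.
\end{align*}
The square bracket is at most $C(\theta+\eta)$ everywhere. We first fix $\theta$ so small that it is at most $c_0c_1/4$ whenever $\eta\le\theta$. By Lemma~\ref{signs}(ii), the first term then absorbs the last one where $y/j\notin\mathcal A$. Next we take $j_0$ large and $\eta_0$ small, so that the bracket is negative where $y/j\in\mathcal A$. We obtain $V_{j-1}-V_j\le C\ip{\Theta_{j-1}}{|e_i|}$. Since $V_j\to0$, summation gives
\[
\ip{\phi_{j_0}}{Q_0}\le V_{j_0}\le C\,\E_0(0)\,.
\]
For $|y|\ge3j_0$ we have $\phi_{j_0}\ge\Phi_{j_0}/2\ge c\rho$, and for $|y|\le3j_0$ we have $|\phi_{j_0}|+\rho\le C\Gamma$. Thus $\phi_{j_0}\ge c\rho-C\Gamma$, and we have shown that
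\[
\rho*Q_n\le C\,(\Gamma*Q_n+\E_n)\,.
\]
Finally, $X_n\ge\Gamma*Q_n-5\eta\,\rho*Q_n\ge\frac12\Gamma*Q_n-C\eta\,\E_n$ after reducing $\eta_0$. These two estimates imply~\eqref{harn}.
\end{proof}

\section{Boundedness and convergence of admissible sequences}\label{conv}
In this section $\eta$ is smaller than a constant which depends only on $d$. We begin with a substitute for the maximum principle.

\begin{proposition}\label{bound}
If $v_0,\dots,v_{n+1}$ is $\eta$-admissible, then
\[
\inf v_0-C\eta\le v_{n+1}\le\sup v_0+C\eta\,,
\]
where $C$ does not depend on $n$.
\end{proposition}

\begin{proof}
Let $k=\min_{i\le n}\inf v_i\in[-2,2]$. We apply Theorem~\ref{H} with $G=G_k$, with $Q_i=v_i-k$ and $R_i=\dv J_{i,k}$ for $0\le i\le n$, and with $Q_i=Q_0$ and $R_i=0$ for $i<0$. Then $e_i=0$ for $0\le i<n$, and $|e_i|\le C$ for $i<0$. Hence
\[
v_{n+1}-k=X_n\ge-C\eta\,e^{-an}\,.
\]
The same argument applies at each earlier step, and the successive decreases of the running infimum add up to at most $C\eta$. For the upper bound, take $k=\max_{i\le n}\sup v_i$ and $Q_i=k-v_i$.
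\end{proof}

\begin{theorem}\label{main}
Fix $\LL$, $g$ and $M_0$. For a sequence of values $h\to0$, let $(v^h_n)_{n\ge0}$ be $\eta$-admissible for $(g,M_0)$, with kernels which may depend on $h$. Assume that $v_0^h(\cdot/h)\to V_0$ in $L^1_{\rm loc}(\R^d)$. Then
\[
V^h(t,x)=v^h_{\lfloor t/h\rfloor}(x/h)
\]
converges in $L^1_{\rm loc}([0,\infty)\times\R^d)$ to the Kru\v zkov solution of $V_t+\dv g(V)=0$ with initial value $V_0$.
\end{theorem}

\begin{proof}
We drop the index $h$ and write $O_n=O[v_n]$. Fix $k\in[-2,2]$, and put $G=G_k$, $J_n=J_{n,k}$ and
\[
P_n=(v_n-k)_+\,,\qquad N_n=(v_n-k)_-\,,\qquad \chi_n=\frac{\rho*P_n^2}{\rho*(v_n-k)^2}\,.
\]
If $v_n\equiv k$, then $J_n=0$ and we take $\chi_n=0$.

First we split~\eqref{step} into two equations. The logarithm of $\rho*q$ is Lipschitz with constant $5$ for every nonzero bounded $q\ge0$. Hence (A2) and the product rule give, in both cases,
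\begin{equation}\label{split}
|\chi_nJ_n|+|\dv(\chi_nJ_n)|\le C\eta\,\rho*P_n^2\,,
\end{equation}
and the same estimate holds with $1-\chi_n$ and $N_n$. Let
\[
X_n=G*P_n+\dv(\chi_nJ_n)\,,\qquad Y_n=G*N_n-\dv((1-\chi_n)J_n)\,.
\]
Then $v_{n+1}-k=X_n-Y_n$, and therefore
\begin{equation}\label{PN}
P_{n+1}=X_n+e_n\,,\qquad N_{n+1}=Y_n+e_n\,,\qquad e_n=-\min(X_n,Y_n)\,.
\end{equation}
We extend $P_n$ and $N_n$ to negative $n$ by their values at $n=0$, with $R_n=0$. Since $\int G=1$, the errors at negative times are bounded by $C\,O_0$. We apply Theorem~\ref{H} to both sequences, with $C\eta$ in place of $\eta$, and denote by $\E_n$ the sum of the two resulting error terms. This yields, for $n\ge0$,
\begin{equation}\label{key}
(e_n)_+\le C\eta\,\E_n\,,\qquad \min(\rho*P_n,\rho*N_n)\le C\,(|e_n|+\E_n)\,.
\end{equation}

Next we show that $e_n$ is nonpositive on average. Let $\varphi\ge0$ be a test function, let $s>0$, and put
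\[
\psi(t,x)=\varphi(t,x)+s\,e^{-t-\sqrt{1+|x|^2}}\,,\qquad \psi_n(x)=\psi(hn,hx)\,.
\]
The first and second derivatives of $\psi$ are bounded by $C_\psi\psi$. Here and below $C_\psi$ may depend on $\psi$, $g$ and $M_0$, but not on $h$ or $k$. Let $Z=\sum_{n\ge0}\ip{\psi_n}{|e_n|}$, which is finite. For small $h$ we have $\psi_{n+i}(x+y)\le e^{a(i+|y|)/2}\psi_n(x)$ for all $n,i\ge0$. Hence
\begin{equation}\label{sumE}
\sum_{n\ge0}\ip{\psi_n}{\E_n}\le C\,\big(Z+\ip{\psi_0}{O_0}\big)\,,
\end{equation}
with $C$ independent of $\psi$. Since $e_n=2(e_n)_+-|e_n|$ and $\eta$ is small, \eqref{key} gives
\begin{equation}\label{dissip}
-\sum_{n\ge0}\ip{\psi_n}{e_n}\ge\tfrac12Z-\ip{\psi_0}{O_0}\,.
\end{equation}
The strong convergence of the bounded initial data implies $h^d\ip{\psi_0}{O_0}\to0$.

On the other hand, (A1) gives $G^\dagger\psi_n=\psi_n+g'(k)\cdot\nabla\psi_n+O(C_\psi h^2\psi_n)$. We test the first equation of~\eqref{PN} with $\psi_n$ and sum by parts, obtaining
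\begin{multline}\label{tested}
-\sum_{n\ge0}\ip{\psi_n}{e_n}=\ip{\psi_0}{P_0}+\sum_{n\ge1}\ip{\psi_n-\psi_{n-1}}{P_n}\\
+\sum_{n\ge0}\ip{\nabla\psi_n}{g'(k)P_n-\chi_nJ_n}+O(C_\psi h^{1-d})\,.
\end{multline}
The right-hand side is bounded by $C_\psi h^{-d}$. By~\eqref{dissip}, so is $Z$.

We now deduce that $v_n$ is locally almost constant at most points. From \eqref{key} and~\eqref{sumE},
\[
\sum_{n\ge0}\ip{\psi_n}{(\rho*P_n)(\rho*N_n)}\le C_\psi h^{-d}\,.
\]
We integrate in $k\in[-2,2]$ and use $\int(r-k)_+(k-r')_+\,dk=(r-r')_+^3/6$ to get
\[
\sum_{n\ge0}\iiint\psi_n(x)\rho(x-y)\rho(x-y')\,|v_n(y)-v_n(y')|^3\,dx\,dy\,dy'\le C_\psi h^{-d}\,.
\]
Restricting to $|x-y|\le1$ and applying H\"older's inequality twice, we obtain first $\sum\ip{\psi_n}{O_n^3}\le C_\psi h^{-d}$ and then
\begin{equation}\label{osc}
\sum_{n\ge0}\ip{\psi_n}{O_n}\le C_\psi h^{-d-2/3}\,.
\end{equation}

It remains to identify the flux in~\eqref{tested}. At a point where $v_n\le k$ we have $\rho*P_n^2\le O_n^2$, and at a point where $v_n>k$ we have $\rho*N_n^2\le O_n^2$. Thus~\eqref{split}, its analogue for $N_n$, and (A3) give
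\[
\big|g'(k)P_n-\chi_nJ_n-1_{\{v_n>k\}}(g(v_n)-g(k))\big|\le C(1+M_0)\,O_n\,.
\]
By~\eqref{osc}, this error contributes at most $C_\psi h^{1/3-d}$ to~\eqref{tested}. Let $\nu$ be the Young measure of a subsequence of $V^h$. We multiply~\eqref{tested} by $h^d$, use~\eqref{dissip}, and let $h\to0$ and then $s\to0$. The result is
\begin{multline*}
\iint\!\!\int\big((u-k)_+\varphi_t+1_{\{u>k\}}(g(u)-g(k))\cdot\nabla\varphi\big)\,d\nu_{t,x}(u)\,dx\,dt\\
+\int(V_0-k)_+\varphi(0,x)\,dx\ge0\,.
\end{multline*}
The second equation of~\eqref{PN} gives the corresponding inequality for $(u-k)_-$. Their sum is~\eqref{mv}, with flux $g$, for $|k|\le2$. For $|k|>2$ the inequality is the same as for $k=\pm2$, because $\nu$ is supported in $[-2,2]$. By Theorem~\ref{unique}, $\nu$ is the Dirac mass at the Kru\v zkov solution. Hence the whole sequence converges strongly.
\end{proof}

\section{Applications to difference schemes}\label{schemes}
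Let $h$ be the mesh size and $\sigma h$ the time step, with $\sigma>0$ fixed. We consider the explicit conservative scheme $U^{n+1}=\mathcal SU^n$ on $\Z^d$, where
\begin{equation}\label{sch}
\mathcal SU(x)=U(x)-\sum_{i=1}^d\big(\mathcal F_i(U)(x+\mathbf e_i)-\mathcal F_i(U)(x)\big)\,.
\end{equation}
Here $\mathbf e_1,\dots,\mathbf e_d$ is the canonical basis, and $\mathcal F(U)(x)=F((U(x+y))_{y\in Y})$ for a finite set $Y\subset\Z^d$. The initial values $U^0$ are the cell averages of $u_0$, and $u^h$ denotes the associated piecewise constant function of $(t,x)$. The linearization of $\mathcal S$ at a constant $u$ is convolution with a finitely supported real sequence $a_u$, whose symbol is $\widehat a_u(\zeta)=\sum_y a_u(y)e^{-iy\cdot\zeta}$. We fix $\bar u\in\R$ and assume that
\begin{itemize}
\item[(S1)] $F\in C^2(\R^Y,\R^d)$ and $F(u,\dots,u)=\sigma f(u)$ for all $u$;
\item[(S2)] there is a $\gamma>0$ such that $|\widehat a_{\bar u}(\zeta)|\le1-\gamma|\zeta|^2$ for $\zeta\in[-\pi,\pi]^d$.
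\end{itemize}

\begin{theorem}\label{scheme}
Under {\rm(S1)} and {\rm(S2)} there is an $R_0>0$ such that, for every $u_0$ with $\|u_0-\bar u\|_\infty\le R_0$, the approximations $u^h$ are bounded on $[0,\infty)\times\R^d$ uniformly in $h$, and converge in $L^1_{\rm loc}([0,\infty)\times\R^d)$ to the Kru\v zkov solution of~\eqref{cl}.
\end{theorem}

\begin{proof}
Fix $\eta$ so small that the results of Section~\ref{conv} apply and $C\eta\le1$ in Proposition~\ref{bound}. We will show that a large power $\mathcal S^T$ generates admissible sequences.

From~\eqref{sch} and (S1) we have $\sum a_u(y)=1$ and $\sum y\,a_u(y)=\sigma f'(u)$. Thus
\[
\log\widehat a_{\bar u}(\zeta)=-i\sigma f'(\bar u)\cdot\zeta-\zeta\cdot B\zeta+O(|\zeta|^3)\,,
\]
where $B$ is real and symmetric, and positive definite by (S2). For an integer $T\ge1$ let $D=(TB)^{1/2}$, and let $q\in\Z^d$ be a point nearest to $T\sigma f'(\bar u)$. We use Case II with $l_i=D^{-1}\mathbf e_i$ and the kernels
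\[
G^u(y)=\det D\;a_u^{*T}(q+Dy)\,,\qquad y\in\LL=D^{-1}\Z^d\,.
\]

We need a weighted form of the local limit theorem for signed sequences (see Thom\'ee~\cite{Th} and Randles and Saloff-Coste~\cite{RS}), which we derive directly. For $|p|\le5$, Fourier inversion and a shift of the contour give
\[
e^{p\cdot y}G^{\bar u}(y)=(2\pi)^{-d}\int_{D[-\pi,\pi]^d}e^{iy\cdot\xi}\,e^{iq\cdot\zeta}\,\widehat a_{\bar u}(\zeta)^T\,d\xi\,,\qquad\zeta=D^{-1}(\xi+ip)\,.
\]
As $T\to\infty$, the factor $e^{iq\cdot\zeta}\widehat a_{\bar u}(\zeta)^T$ tends to $e^{-(\xi+ip)\cdot(\xi+ip)}$, uniformly for bounded $\xi$ and $|p|\le5$. The expansion above near $0$, and (S2) away from $0$, show that
\[
|e^{i\sigma f'(\bar u)\cdot\zeta}\,\widehat a_{\bar u}(\zeta)|\le\exp\big(-c'|\operatorname{Re}\zeta|^2+C'|\operatorname{Im}\zeta|^2\big)
\]
for $\operatorname{Re}\zeta\in[-\pi,\pi]^d$ and small $\operatorname{Im}\zeta$, with constants depending on the scheme. So the integrand is dominated by a fixed Gaussian. Taking $p=5y/|y|$, we obtain $\sup_y|G^{\bar u}-\Gamma|/\rho\to0$. We fix $T$ so that this supremum is at most $\eta/2$ and $\sum|l_i|\le\eta$. From now on $C_T$ denotes constants which depend on $T$ and on the scheme.

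For $0<R\le1$ and $0\le r<T$, define
\begin{gather*}
v_n(y)=R^{-1}\big(U^{r+nT}(nq+Dy)-\bar u\big)\,,\\
g(k)=D^{-1}\big(T\sigma R^{-1}(f(\bar u+Rk)-f(\bar u))-kq\big)\,.
\end{gather*}
Let $|k|\le2$, $u=\bar u+Rk$ and $G_k=G^u$. This kernel has mass $1$ and mean $g'(k)$. The difference $G_k-G^{\bar u}$ is supported in a fixed finite set and bounded by $C_TR$. Hence (A1) holds for small $R$.

The map $\mathcal S^T$ has the form~\eqref{sch} with the flux $\sum_{j<T}\mathcal F\circ\mathcal S^j$. This is a $C^2$ function of finitely many values, equal to $T\sigma f$ on constants. Let $\mathcal R$ be the remainder of its first order Taylor expansion at the constant $u$. Then~\eqref{step} holds with
\[
J_{n,k}(y)=-R^{-1}D^{-1}\mathcal R(U^{r+nT})\big((n+1)q+Dy\big)\,.
\]
If $|v_n|\le2$, Taylor's formula gives $|J_{n,k}|+|\dv J_{n,k}|\le C_TR\,\rho*(v_n-k)^2$, so that (A2) holds for small $R$. The expression in (A3) vanishes when $v_n$ is constant. It is a Lipschitz function of finitely many values of $v_n$, so (A3) holds with some $M_0$.

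We fix such an $R$, and choose $R_0$ so small that $|U^r-\bar u|\le R$ for $0\le r<T$. Then $|v_0|\le1$. By induction, Proposition~\ref{bound} gives $|v_n|\le2$ for all $n$. Thus $|u^h-\bar u|\le2R$, and the infinite sequence is admissible.

For each $r<T$, the piecewise constant function associated with $U^r$ tends to $u_0$ in $L^1_{\rm loc}$, since $\mathcal S$ is local, is locally Lipschitz and fixes constants. Moreover, $u$ is the Kru\v zkov solution of~\eqref{cl} exactly when $R^{-1}(u(T\sigma t,qt+Dx)-\bar u)$ is the Kru\v zkov solution for $g$ with the corresponding initial value. Theorem~\ref{main}, applied for each $r$, finishes the proof.
\end{proof}

\begin{remark}
Take any scheme satisfying (S1) and the von Neumann condition $|\widehat a_{\bar u}|\le1$. Follow each step by the smoothing $U\mapsto U+\theta\Delta_1U$, where $\Delta_1$ is the nearest neighbor Laplacian and $0<\theta<1/(2d)$. The resulting scheme satisfies (S1) and (S2), however small $\theta$ is, and in general it is not monotone. The von Neumann condition alone is not sufficient. For $f(u)=u^2/2$ and $\bar u=0$, the Lax--Wendroff scheme has stationary expansion shocks of arbitrarily small amplitude.
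\end{remark}

\section{Applications to diffusion-dispersion limits}\label{disp}
Let $\Pi$ be a real homogeneous cubic polynomial on $\R^d$, and consider
\begin{equation}\label{dd}
u_t+\dv f(u)=\ep\Delta u+\delta\,\Pi(\nabla)u\,,\qquad u(0,\cdot)=u_0^\ep\,,
\end{equation}
with $f\in C^\infty(\R,\R^d)$ and $\delta=\delta(\ep)$. The choice $\Pi(\nabla)=\sum\partial_i^3$ is that of~\cite{KL}, and $\Pi(\nabla)=\partial_1\Delta$ gives the Zakharov--Kuznetsov--Burgers equation. We call a solution \emph{smooth} if all its derivatives are bounded on bounded time intervals. Let $m=3d+1$. We assume that there are $\bar u\in\R$ and $R,M>0$ such that
\begin{itemize}
\item[(D1)] $R^{j-1}|f^{(j)}(u)|\le M$ for $2\le j\le m$ and $|u-\bar u|\le2R$;
\item[(D2)] all derivatives of $u_0^\ep$ are bounded, $|\partial^\alpha(u_0^\ep-\bar u)|\le R\,(M/\ep)^{|\alpha|}$ for $|\alpha|\le m$, and $u_0^\ep\to u_0$ in $L^1_{\rm loc}$.
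\end{itemize}
For any $u_0\in L^\infty$ these conditions hold, with $R\ge\|u_0-\bar u\|_\infty$ and $M$ large, when $u_0^\ep$ is a mollification of $u_0$ at scale $\ep$. For $R\le1$ one can take $M$ proportional to $R$, after mollifying at scale $C\ep/M$.

\begin{theorem}\label{dispersion}
There is a $K_0>0$, depending only on $d$ and $\Pi$, such that if {\rm(D1)} and {\rm(D2)} hold and
\[
M\,|\delta|\le K_0\,\ep^2\,,
\]
then~\eqref{dd} has a unique global smooth solution $u^\ep$. It satisfies $|u^\ep-\bar u|\le2R$, and it converges in $L^1_{\rm loc}([0,\infty)\times\R^d)$ to the Kru\v zkov solution of~\eqref{cl} as $\ep\to0$.
\end{theorem}

\begin{proof}
Constants may now depend also on $\Pi$. Let $\vartheta\in(0,1)$ be small, and put $K_0=\vartheta^2$ and $h=\vartheta\ep/M$. The function
\[
v(t,x)=R^{-1}\big(u^\ep(h^2t/\ep,\;hx+f'(\bar u)h^2t/\ep)-\bar u\big)
\]
satisfies
\begin{equation}\label{norm}
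v_t+\dv g(v)=\Delta v+\kappa\,\Pi(\nabla)v\,,
\end{equation}
where $\kappa=\delta/(\ep h)$ and $g(v)=\frac{\vartheta}{MR}(f(\bar u+Rv)-f(\bar u)-Rvf'(\bar u))$. The flux $g$ does not depend on $\ep$, and $g(0)=g'(0)=0$. Moreover,
\[
|\kappa|\le\vartheta\,,\qquad\|g\|_{C^m[-2,2]}\le C\vartheta\,,\qquad|\partial^\alpha v(0)|\le1\quad\text{for }|\alpha|\le m\,.
\]

We start with linear estimates. For $|k|\le2$ let $L_k=\Delta+\kappa\Pi(\nabla)-g'(k)\cdot\nabla$, and let $G_{k,t}$ be the kernel of $e^{tL_k}$. Shift its Fourier integral by an imaginary vector of length $5$ in the direction of $y$. On the new contour the symbol of $L_k-\Delta$ has real part $O(\vartheta(1+|\xi|^2))$ and modulus $O(\vartheta(1+|\xi|^3))$. Hence
\begin{equation}\label{kernel}
|G_{k,1}-\Gamma|\le C\vartheta\rho\,,\qquad|G_{k,t}|+|\nabla G_{k,t}|\le C\rho\quad\text{for }\tfrac12\le t\le1\,.
\end{equation}
Also, $G_{k,1}$ has mass $1$ and mean $g'(k)$. This is (A1).

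Let $\omega(x)=\exp(-\Lambda\sqrt{1+|x-x_0|^2})$ with $\Lambda=5$ or $\Lambda=15$, and put $E_i(z)=\sum_{|\alpha|\le i}\int\omega|\partial^\alpha z|^2$. Since $\Pi(\nabla)$ is skew-adjoint, $2\int\omega z\,\Pi(\nabla)z=-\int z\,[\Pi(\nabla),\omega]z$. The commutator has order two, so this is bounded by $CE_1(z)$. For small $\vartheta$, a smooth solution of $z_t=L_kz+\dv B+B_0$ therefore satisfies
\[
\tfrac{d}{dt}E_i(z)+c\,E_{i+1}(z)\le C\big(E_i(z)+E_i(B)+E_i(B_0)\big)\,,
\]
with constants depending also on $i$. We apply Gronwall's lemma to $E_i$, and to $\sum_{l\le i}c_2^lt^lE_l$ with $c_2$ small. For $0\le t\le1$ this gives
\begin{align}
E_i(z(t))&\le CE_i(z(0))+C\int_0^t\big(E_i(B)+E_i(B_0)\big)\,,\label{Ea}\\
t^iE_i(z(t))&\le CE_0(z(0))+C\int_0^t\big(E_i(B)+E_i(B_0)\big)\,.\label{Eb}
\end{align}
If $B_0=0$ and $B=bz$ with $\|b\|_{C^i}\le C$, the integrals are absorbed in Gronwall's lemma and can be omitted.

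Let $\|z\|_i^2=\sup_{x_0}E_i(z)$, with $\Lambda=5$, be the uniformly local Sobolev norm of Kato~\cite{Ka}. It controls the $C^{i-d}$ norm. By~\eqref{Ea} and the usual contraction argument, \eqref{norm} has a unique local smooth solution, which can be continued as long as $\|v\|_m$ is bounded.

Let $[0,t_*]$ be an interval on which the solution exists and $|v|\le2$. If $\|v\|_m\le A$, the chain rule gives $\|g(v)\|_m\le\vartheta\,C(A)$. We use~\eqref{Ea} for $t\le1$, and~\eqref{Eb} on $[t-1,t]$ for $t\ge1$. As long as $\|v\|_m\le A$, we obtain $\|v(t)\|_m\le C_0+\vartheta\,C(A)$, with $C_0$ independent of $A$. Taking $A=C_0+1$ and $\vartheta$ small, we conclude by continuity that
\begin{equation}\label{reg}
\|v(t)\|_{C^{2d+1}}\le C\|v(t)\|_m\le C\qquad\text{on }[0,t_*]\,.
\end{equation}

Next we verify (A2) and (A3) for a unit time step in $[0,t_*]$, which we translate to $[0,1]$. For a constant $k'\in[-2,2]$, the function $z=v-k'$ solves $z_t=L_0z-\dv(bz)$ with $b=\int_0^1g'(k'+\theta z)\,d\theta$. By~\eqref{reg}, $b$ is bounded in $C^{2d+1}$. Hence~\eqref{Eb}, with $i=0$ and $i=2d+1$, gives
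\begin{equation}\label{smooth}
\begin{aligned}
\rho*z(t)^2&\le C\,\rho*z(0)^2&&\text{for }0\le t\le1\,,\\
|\partial^\alpha z(t)|^2&\le C\,\rho*z(0)^2&&\text{for }\tfrac12\le t\le1\,,\ |\alpha|\le d+1\,.
\end{aligned}
\end{equation}
We also need the following observation. Let $q\ge0$ satisfy $q(x+y)\le e^{5|y|}q(x)$. Suppose that $\rho*|B_0(t)|\le q$ for $t\le\frac12$, and that $|\partial^\alpha B_0(t)|\le q$ for $\frac12\le t\le1$ and $|\alpha|\le d+1$. Then the solution of $Z_t=L_kZ+B_0$, $Z(0)=0$, satisfies
\begin{equation}\label{obs}
|Z(1)|+|\nabla Z(1)|\le Cq\,.
\end{equation}
Indeed, the contribution of $t\le\frac12$ is bounded by~\eqref{kernel}. The contribution of $t\ge\frac12$ at a point $x_0$ is bounded by~\eqref{Ea}, with $i=d+1$ and $\Lambda=15$, and Sobolev's inequality.

Put $F_k(v)=g(v)-g(k)-g'(k)(v-k)$, and let $J$ solve $J_t=L_kJ-F_k(v)$ with $J(0)=0$. Then
\[
v(1)-k=G_{k,1}*(v(0)-k)+\dv J(1)\,.
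\]
The function $F_k(v)$ is $(v-k)^2$ times a function whose $C^{d+1}$ norm is at most $C\vartheta$. By~\eqref{smooth} with $k'=k$, we may apply~\eqref{obs} with $q=C\vartheta\,\rho*(v(0)-k)^2$. This is (A2) with $\eta=C\vartheta$.

For (A3), fix $x$ and take $k'=v(0,x)$. The function $Z=J+tF_k(k')$ has the source $F_k(k')-F_k(v)$, which is $v-k'$ times a function bounded in $C^{d+1}$. So~\eqref{obs} applies with $q=C(\rho*(v(0)-k')^2)^{1/2}$. At the point $x$ it gives $|J(1,x)+F_k(v(0,x))|\le C\,O[v(0)](x)$, as required.

We have shown that $v(s),v(s+1),\dots$ is $C\vartheta$-admissible in Case I as long as the times remain in $[0,t_*]$. Proposition~\ref{bound} gives $|v(n)|\le1+C\vartheta$ at integer times. By~\eqref{reg} we have $|v_t-\Delta v|\le C\vartheta$, so the maximum principle for the heat equation extends this bound to all of $[0,t_*]$. For small $\vartheta$ we thus have $|v|\le3/2$ there. By continuity, the solution is global and $|v|\le2$.

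Finally, let $s\in[0,1)$. The first line of~\eqref{smooth}, with $k'=v(0,x)$, gives
\[
\rho*|v(s)-v(0)|^2\le C\,O[v(0)]^2\,.
\]
It follows that $v(s,\cdot/h)$ has the same limit $V_0=(u_0-\bar u)/R$ in $L^1_{\rm loc}$ as $v(0,\cdot/h)$. By Theorem~\ref{main}, $v(s+\lfloor t/h\rfloor,x/h)$ converges to the Kru\v zkov solution $V$ for $g$ with initial value $V_0$. We integrate in $s$, using dominated convergence and the continuity of $V$ in time, and obtain $v(t/h,x/h)\to V$ in $L^1_{\rm loc}$. Since
\[
v(t/h,x/h)=R^{-1}\big(u^\ep(\vartheta t/M,\;x+f'(\bar u)\vartheta t/M)-\bar u\big)\,,
\]
this is the stated convergence.
\end{proof}

\begin{remark}
The theorem is false for large $K_0$, as the waves of~\cite{JMS} show. Take $f(u)=(u^3,0,\dots,0)$, $\Pi(\nabla)=\partial_1^3$ and $\delta=\ep^2$. Let $u_-=1$ and $u_+=\sqrt2/3-1$, and let $U$ be a decreasing solution of $U'=(U-u_-)(U-u_+)/\sqrt2$ joining these states. With $s=u_-^2+u_-u_++u_+^2$, the function $U((x_1-st)/\ep)$ solves~\eqref{dd}, and (D1)--(D2) hold for some $R$ and $M$. Its limit violates Oleinik's entropy condition, because the chord joining the two states crosses the graph of $u^3$ at $-\sqrt2/3\in(u_+,u_-)$.
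\end{remark}

\end{document}
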